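# Global regularity and trend to equilibrium for the spatially homogeneous relativistic Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially homogeneous relativistic Landau equation with Coulomb interaction. We show that every initial density with finite mass, energy and entropy generates a global classical solution. This solution is bounded uniformly for times away from zero, and it converges to a Maxwell–Jüttner distribution. For bounded data with polynomial decay it is unique, so regular solutions do not blow up. No smallness or symmetry is required. The proof uses a Lyapunov functional built from the entropy and a Fisher information whose metric depends on the momentum.

## 1 Introduction

This paper concerns the regularity of solutions to the relativistic Landau equation of Belyaev and Budker [2] in the spatially homogeneous case,

$$
\partial_t f=\operatorname{div}_p\int_{\mathbb R^3}\Phi(p,q)\big(f(q)\nabla f(p)-f(p)\nabla f(q)\big)\,dq,\qquad f_{|t=0}=f_0. \tag{1.1}
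$$

The unknown $f(t,p)\ge0$ is the momentum distribution of fast charged particles undergoing Coulomb collisions. All physical constants are set to one. A particle with momentum $p\in\mathbb R^3$ has energy $p_0=\sqrt{1+|p|^2}$ and velocity $\hat p=p/p_0$. The relative motion of two particles has Lorentz factor $\gamma=p_0q_0-p\cdot q$ and momentum $\varrho=\sqrt{\gamma^2-1}$. The collision kernel is

$$
\Phi=\frac{\gamma^2}{p_0q_0\,\varrho^3}\,S,\qquad S=\varrho^2I-p\otimes p-q\otimes q+\gamma\,(p\otimes q+q\otimes p).
$$

Equation (1.1) formally *conserves mass, momentum and energy*. Its *steady states* are the Maxwell–Jüttner distributions

$$
f_\infty(p)=\exp(a+b\cdot p-\beta p_0),\qquad \beta>|b|, \tag{1.2}
$$

and the *entropy* $H[f]=\int f\log f\,dp$ decreases along solutions. These properties alone do not keep $f$ bounded. The kernel is singular like $|p-q|^{-1}$, and expanding the divergence produces a reaction term proportional to $f^2/p_0$. This raises the question of whether a smooth solution can blow up in finite time.

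For the classical Landau equation, global weak solutions were constructed by Villani [16] and studied further by Desvillettes [4]. Guillen and Silvestre [7] then excluded blow-up by proving that the Fisher information decreases. Their result was extended to rough data in [5, 9].

Less is known about (1.1). Lemou [11] analysed the linearized operator, and Strain and Guo [13] constructed global solutions near equilibrium. For large data, Strain and Tasković [14] proved an entropy dissipation estimate and the existence of weak solutions. Strain and Wang [15] proved uniqueness under the assumption $p_0^7f\in L^1_tL^\infty_p$, and conditional regularity estimates were obtained in [8]. To our knowledge, global regularity for large data has remained open.

The argument of [7] uses two facts. The surfaces of constant total momentum and energy are round spheres, and the collision frequency is constant on each of them. For (1.1) these surfaces are ellipsoids of arbitrarily large eccentricity, and the frequency varies along them.

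In this paper we overcome this with an idea that Arnold and Toshpulatov [1] used for the linear relativistic Fokker–Planck equation. They measure the gradient with a state-dependent matrix whose momentum block is a scalar multiple of $I+p\otimes p$. They then absorb the resulting errors by adding a large multiple of the basic dissipated functional. They mention the (linearized) relativistic Landau equation as a possible further application, but do not address its nonlinear regularity problem.

We insert a matrix of this type into the Fisher information. The most singular terms in its time derivative can then be handled by the lifting method and the spherical inequality of [7]. The remaining terms are singular like $|p-q|^{-2}$, and Hardy's inequality bounds them through the entropy dissipation.

The paper is organized as follows. Section 2 states the results. Section 3 constructs the Lyapunov functional. Section 4 proves global regularity and uniqueness, and Section 5 proves convergence to equilibrium. We conclude in Section 6 and collect technical lemmas in the Appendix.

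## 2 Setting and main results

Integrating by parts in $q$, we understand (1.1) as

$$
\partial_tf=\operatorname{div}\big(A[f]\nabla f+V[f]f\big),\qquad A[f]=\int\Phi\,f(q)\,dq,\quad V[f]=\int(\operatorname{div}_q\Phi)\,f(q)\,dq. \tag{2.1}
$$

We use the Fisher information and a weighted version of it,

$$
\mathcal I[f]=\int\frac{|\nabla f|^2}{f}\,dp,\qquad \mathcal J[f]=\int\frac{\nabla^Tf\,P\,\nabla f}{f}\,dp,\qquad P(p)=\frac{I+p\otimes p}{p_0^2}.
$$

Note that $p_0^{-2}I\le P\le I$, so $\mathcal J\le\mathcal I$. The mass can be normalized by rescaling time.

**Assumption 2.1.** $f_0\ge0$, $\int f_0\,dp=1$, $\int p_0f_0\,dp\le E_0$ and $H[f_0]\le H_0$.

**Theorem 2.2 (Global regularity).** *Let Assumption 2.1 hold. Then (2.1) has a solution $f\ge0$ on $(0,\infty)\times\mathbb R^3$ such that $f$, $\partial_tf$ and all their $p$-derivatives are continuous. It conserves mass, momentum and energy, and $f(t)\to f_0$ in distributions as $t\to0$. For all $t>0$,*

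$$
\mathcal J[f(t)]\le C(1+t^{-1}),\qquad \|f(t)\|_{L^\infty}\le C(1+t^{-6}), \tag{2.2}
$$

*where $C$ depends only on $E_0$ and $H_0$. Moreover, $\sup_{t\ge\tau}\|f(t)\|_{C^k(B_R)}<\infty$ for all $k$, $R$ and $\tau>0$.*

For bounded data with some decay, this is the only regular solution.

**Theorem 2.3 (Uniqueness and absence of blow-up).** *Assume in addition that $f_0\le Mp_0^{-l}$ for some $l\ge5$. Then $f$ is bounded on $(0,\infty)\times\mathbb R^3$, and $f(t,p)\le Ce^{Ct}p_0^{-l}$ with $C=C(E_0,H_0,M,l)$. For every $T>0$, it is the unique distributional solution with initial datum $f_0$ in the class*

$$
p_0^5f\in L^\infty((0,T)\times\mathbb R^3),\qquad p_0^2\nabla f\in L^2((0,T)\times\mathbb R^3). \tag{2.3}
$$

In particular, every smooth, rapidly decaying solution on a finite time interval extends to a global one. Our last result describes the long-time behavior.

**Theorem 2.4 (Trend to equilibrium).** *Let $f$ be the solution from Theorem 2.2. Then, as $t\to\infty$, $f(t)\to f_\infty$ in $L^1(p_0\,dp)$ and in $C^k_{\rm loc}$ for every $k$. Here $f_\infty$ is the distribution (1.2) with the mass, momentum and energy of $f_0$.*

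## 3 Estimate on the weighted Fisher information

### 3.1 Preliminaries

We write $\mathbf p=(p_0,p)$ and use the Minkowski product of signature $(-,+,+,+)$, so that $\langle\mathbf p,\mathbf q\rangle=-\gamma$. Let $e_1,e_2,e_3$ be the standard basis of $\mathbb R^3$. Set $G(p)=I+p\otimes p$, $n=p/(1+p_0)$, and

$$
Z_j=\partial_{p_j}+n_j\,p\cdot\nabla_p=\frac{1-|n|^2}{2}\,\partial_{n_j},\qquad \mathbf e_j=Z_j\mathbf p=(p_j,\ e_j+n_jp).
$$

Direct computation shows that $\mathbf p,\mathbf e_1,\mathbf e_2,\mathbf e_3$ are Minkowski orthonormal and that

$$
\begin{gathered}
\sum_jZ_j\otimes Z_j=G,\qquad Z_j\mathbf e_k=\delta_{jk}\Big(\mathbf p-\sum_ln_l\mathbf e_l\Big)+n_k\mathbf e_j,\\
[Z_j,Z_k]=n_kZ_j-n_jZ_k,\qquad \operatorname{div}Z_j=(3+p_0^{-1})\,n_j .
\end{gathered}\tag{3.1}
$$

Thus $G^{-1}$ is the metric $|d\mathbf p|^2$ of the mass shell. Its volume element $dp/p_0$ is Lorentz invariant, and so

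$$
\int\psi(\varrho(p,q))\,\frac{dq}{q_0}=\int\psi(|q|)\,\frac{dq}{q_0}. \tag{3.2}
$$

We regularize the kernel by

$$
\Phi_\varepsilon=\frac{\lambda_\varepsilon}{p_0q_0}\,S,\qquad \lambda_\varepsilon=\gamma^2(\varepsilon^2+\varrho^2)^{-3/2},\qquad 0\le\varepsilon\le1.
$$

The corresponding coefficients are $A_\varepsilon$ and $V_\varepsilon$, and $Q_\varepsilon(f)=\operatorname{div}(A_\varepsilon[f]\nabla f+V_\varepsilon[f]f)$. The next lemma is proved in Appendix 7.1. For $\varepsilon=0$, formulas of the type (iii) appear in [11, 13].

**Lemma 3.1.** *The following hold.*

*(i) We have*

$$
\frac{p_0}{2q_0}\le\gamma\le2p_0q_0,\qquad \gamma-1\ge\frac{|p-q|^2}{2p_0q_0}.
$$

*In particular, $p_0$ and $q_0$ are comparable when $\varrho\le1$.*

*(ii) For $p\neq q$, let $w_1,w_2$ be the spatial parts of an orthonormal basis of $\{\mathbf p,\mathbf q\}^\perp$. Then*

$$
S=\varrho^2G(p)-(\gamma p-q)\otimes(\gamma p-q)=\varrho^2(w_1\otimes w_1+w_2\otimes w_2).
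$$

*Moreover, $S(\hat p-\hat q)=0$ and $\xi^T\Phi_\varepsilon\xi\ge\frac12|(\hat p-\hat q)\times\xi|^2$.*

*(iii) For $p\ne q$,*

$$
\operatorname{div}_q\Phi_\varepsilon=\frac{2\lambda_\varepsilon}{p_0q_0}(\gamma p-q),\qquad \operatorname{div}_p\Phi_\varepsilon=\frac{2\lambda_\varepsilon}{p_0q_0}(\gamma q-p),\qquad \operatorname{div}_p\operatorname{div}_q\Phi_\varepsilon=\frac{k_\varepsilon}{p_0q_0},
$$

*where $k_\varepsilon=4\gamma\varrho^2(\varepsilon^2+\varrho^2)^{-3/2}+6\varepsilon^2\gamma^3(\varepsilon^2+\varrho^2)^{-5/2}$.*

*(iv) $|\Phi_\varepsilon|\le C(1+\varrho^{-1})$ and $q_0|\operatorname{div}_q\Phi_\varepsilon|+p_0|\operatorname{div}_p\Phi_\varepsilon|\le C(1+\varrho^{-2})$.*

*(v) For $\varepsilon>0$, $\Phi_\varepsilon$ and all its derivatives are bounded on $\mathbb R^6$. On $\{\varrho\ge\delta\}$, $\delta>0$, these bounds are uniform in $\varepsilon\in[0,1]$.*

We call $f\ge0$ *admissible* if $\int f=1$, $\int p_0f\le E_0+1$ and $H[f]\le H_0+1$. As is standard, $\int f|\log f|$ is then bounded in terms of $E_0$ and $H_0$. Let $\mathcal C$ be the class of functions $f=he^{-p_0}$ with $h\in C_b^\infty(\mathbb R^3)$ and $\inf h>0$. For $f\in\mathcal C$, all derivatives of $\log f$ are bounded, which justifies the integrations by parts below. The entropy dissipation is

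$$
D_\varepsilon[f]=\frac12\iint\xi^T\Phi_\varepsilon\,\xi\;f(p)f(q)\,dp\,dq,\qquad \xi=\nabla\log f(p)-\nabla\log f(q).
$$

From now on, constants are independent of $\varepsilon$ and may depend on $E_0$ and $H_0$, unless stated otherwise. The following estimate is due to [14] for $\varepsilon=0$; see [4, 6] for the classical equation. We need it uniformly in $\varepsilon$.

**Lemma 3.2.** *There is $\kappa>0$ such that $A_\varepsilon[f]\ge\kappa I$ for every admissible $f$. If also $f\in\mathcal C$, then $\mathcal I[f]\le C(1+D_\varepsilon[f])$.*

*Proof.* At least half of the mass of $f$ lies in the ball $\{q_0\le2E_0+2\}$. For a unit vector $\zeta$, the part of this ball where $|(\hat p-\hat q)\times\zeta|\le\delta$ has measure at most $C\delta^2$. By the entropy bound, it carries mass at most $1/4$ if $\delta$ is small. Hence

$$
\int|(\hat p-\hat q)\times\zeta|^2f(q)\,dq\ge\delta^2/4,
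$$

and Lemma 3.1(ii) gives the first claim.

Let $\Psi=|\hat p-\hat q|^2I-(\hat p-\hat q)\otimes(\hat p-\hat q)$. Using $\Phi_\varepsilon\ge\Psi/2$ and expanding the square, we get

$$
D_\varepsilon[f]\ge\frac{\delta^2}{8}\,\mathcal I[f]-\frac12\iint\nabla^Tf(p)\,\Psi\,\nabla f(q)\,dp\,dq .
$$

The last integral is bounded after two integrations by parts, since $\Psi$ has bounded derivatives. ∎

**Lemma 3.3.** *Let $0<\varepsilon\le1$. For every admissible initial datum in $\mathcal C$, the equation $\partial_tf=Q_\varepsilon(f)$ has a global solution $f=he^{-p_0}$. The function $h$ is $C^1$ in time with values in $C_b^\infty$, and it is bounded below by a positive constant on bounded time intervals. Mass, momentum and energy are conserved, and $\frac{d}{dt}H[f]=-D_\varepsilon[f]$.*

The proof is in Appendix 7.3. These solutions stay admissible, and Lemma 3.2 gives

$$
\int_0^\infty D_\varepsilon[f]\,dt\le C,\qquad \int_{t_1}^{t_2}\mathcal I[f]\,dt\le C(1+t_2-t_1). \tag{3.3}
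$$

We shall also use Hardy's inequality for $\sqrt f$, in the form

$$
\sup_p\int\frac{f(q)}{|p-q|^2}\,dq\le\mathcal I[f]. \tag{3.4}
$$

### 3.2 The Lyapunov functional

The derivative of $\mathcal J$ at $f$ in the direction $g$ is

$$
\mathcal J'(f)g=\int\big(2\,\nabla^T\!\log f\;P\,\nabla g-g\,\nabla^T\!\log f\;P\,\nabla\log f\big)\,dp .
$$

The main estimate of the paper is the following.

**Proposition 3.4.** *There is an absolute constant $C$ such that, for all $0<\varepsilon\le1$ and all $f\in\mathcal C$ of mass one,*

$$
\mathcal J'(f)\,Q_\varepsilon(f)\le C\big(1+\mathcal J[f]+\mathcal I[f]\,\mathcal J[f]\big).
$$

*Proof.* **Step 1, centre-of-momentum variables.** Each pair $(p,q)$ can be written uniquely as

$$
\mathbf p=z_0\mathbf m+\sum_kz_k\mathbf e_k(m),\qquad \mathbf q=z_0\mathbf m-\sum_kz_k\mathbf e_k(m),
$$

with $m,z\in\mathbb R^3$ and $z_0=\sqrt{1+|z|^2}$. Put $z=s\sigma$ with $\sigma\in\mathbb S^2$. Then

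$$
\gamma=1+2s^2,\qquad \varrho^2=4s^2(1+s^2),\qquad p_0=m_0(z_0+z\cdot\hat m),\qquad q_0=m_0(z_0-z\cdot\hat m).
$$

Exchanging $p$ and $q$ replaces $\sigma$ by $-\sigma$. In Steps 1 and 2, the symbols $Z_j$, $\mathbf e_j$ and $n$ refer to the variable $m$. Note that $\hat m=2n/(1+|n|^2)$.

Let $\tau_j=(n\cdot z)e_j-z_jn$, which is orthogonal to $z$, and let $\tilde Z_j=Z_j-\tau_j\cdot\nabla_z$. By (3.1),

$$
\partial_{z_j}\mathbf p=\mathbf e_j+\frac{z_j}{z_0}\mathbf m,\quad \partial_{z_j}\mathbf q=-\mathbf e_j+\frac{z_j}{z_0}\mathbf m,\quad \tilde Z_j\mathbf p=z_0\partial_{z_j}\mathbf p,\quad \tilde Z_j\mathbf q=-z_0\partial_{z_j}\mathbf q .
$$

Hence, in the frame $(\tilde Z,\partial_z)$, the forms $|d\mathbf p|^2$ and $|d\mathbf q|^2$ have the Gram matrices

$$
\begin{pmatrix}z_0^2B&\pm z_0B\\ \pm z_0B&B\end{pmatrix},\qquad B=I-\frac{z\otimes z}{z_0^2}.
$$

Their sum has determinant $64z_0^2$. Therefore

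$$
dp\,dq=p_0q_0\,d\mu\,d\sigma,\qquad d\mu=8z_0s^2\,ds\,\frac{dm}{m_0}. \tag{3.5}
$$

The matrix $\mathbf P=P(p)\oplus P(q)$ is the inverse of the metric $p_0^2|d\mathbf p|^2+q_0^2|d\mathbf q|^2$. By the formulas above, this metric has the Gram matrix $2m_0^2\,\mathcal G(n,z)$ in the frame $(Z,\partial_z)$. Here $\mathcal G$ is smooth on $\{|n|\le1\}\times\mathbb R^3$, and $\mathcal G(n,0)$ is the identity.

We now introduce seven vector fields,

$$
Y_j=Z_j,\qquad Y_{3+j}=(e_j\times\sigma)\cdot\nabla_z\quad(j=1,2,3),\qquad Y_7=\partial_s .
$$

They all commute with the spherical Laplacian $\Delta_\sigma$. Moreover,

$$
\nabla_z=\sigma Y_7+\sum_j(e_j\times\sigma)Y_{3+j},\qquad |Y\varphi|^2=|Z\varphi|^2+|\nabla_z\varphi|^2 .
$$

Summing over repeated Greek indices, we obtain for small $s$

$$
\nabla^T\varphi\,\mathbf P\,\nabla\psi=\frac{1}{2m_0^2}\,N_{\alpha\beta}\,Y_\alpha\varphi\,Y_\beta\psi,\qquad N=I+K, \tag{3.6}
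$$

where $K$ is symmetric and

$$
|K|+|\nabla_\sigma K|+|\Delta_\sigma K|\le Cs. \tag{3.7}
$$

This bound is uniform in $m$ because $n$ ranges over a compact set. Fix $s_0\le1$ such that, for $s\le s_0$, (3.7) holds and $|K|\le1/8$ in operator norm.

Choose smooth functions $\chi_1,\chi_2\ge0$ of $s$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,s_0/2]$ and $\chi_1=0$ on $[s_0,\infty)$. We split $Q_\varepsilon=Q^{(1)}+Q^{(2)}$, where $Q^{(i)}$ has the kernel $\chi_i^2\Phi_\varepsilon$.

**Step 2, close collisions.** Following [7], we lift the operator to $\mathbb R^6$. Let $F=f(p)f(q)$, $u=\log F$, and

$$
\Theta=(\nabla_p-\nabla_q)\cdot\big(\chi_1^2\,\Phi_\varepsilon\,(\nabla_p-\nabla_q)F\big).
$$

The function $\Theta$ is symmetric in $p$ and $q$, and $\int\Theta\,dq=Q^{(1)}(f)$. Since $\nabla_pu$ does not depend on $q$,

$$
2\,\mathcal J'(f)Q^{(1)}(f)=\iint\big(2\,\nabla^Tu\,\mathbf P\,\nabla\Theta-\Theta\,\nabla^Tu\,\mathbf P\,\nabla u\big)\,dp\,dq. \tag{3.8}
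$$

The space $\{\mathbf p,\mathbf q\}^\perp$ consists of the vectors $\sum\tau_k\mathbf e_k$ with $\tau\perp z$. If $w$ is the spatial part of such a vector, then $w\cdot(\nabla_p-\nabla_q)=\tau\cdot\nabla_z$. Testing $\Theta$ against a smooth function and using Lemma 3.1(ii) and (3.5), we find

$$
\Theta=\frac{b(s)}{p_0q_0}\,\Delta_\sigma F,\qquad b=\chi_1^2a,\qquad a=\frac{4(1+s^2)(1+2s^2)^2}{(\varepsilon^2+4s^2+4s^4)^{3/2}} .
$$

For $0<s\le s_0$ we have

$$
a\le Cs^{-3},\qquad |b'|\le\frac{3b}{s}+C\chi_1a. \tag{3.9}
$$

Set $u_\alpha=Y_\alpha u$ and $\ell_\beta=-Y_\beta\log(p_0q_0)$. Since $p_0q_0=m_0^2\big(1+s^2-(z\cdot\hat m)^2\big)$, both $\ell$ and $\nabla_\sigma\ell$ are bounded for $s\le s_0$. The commutation property gives

$$
p_0q_0\,Y_\beta\Theta=b\,\Delta_\sigma(Fu_\beta)+(b'\delta_{\beta7}+b\ell_\beta)\,\Delta_\sigma F .
$$

We insert this into (3.8) and use (3.5), (3.6) and the identity

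$$
u_\alpha\Delta_\sigma(Fu_\beta)+u_\beta\Delta_\sigma(Fu_\alpha)-u_\alpha u_\beta\Delta_\sigma F=\Delta_\sigma(Fu_\alpha u_\beta)-2F\,\nabla_\sigma u_\alpha\cdot\nabla_\sigma u_\beta .
$$

After integrating by parts on each sphere, (3.8) becomes $\int\frac{T}{2m_0^2}\,d\mu$, where

$$
\begin{aligned}
T=\int_{\mathbb S^2}F\Big[&-2b\,N_{\alpha\beta}\nabla_\sigma u_\alpha\cdot\nabla_\sigma u_\beta+b\,(\Delta_\sigma K_{\alpha\beta})\,u_\alpha u_\beta\\
&-2\,\nabla_\sigma u\cdot\nabla_\sigma\big(N_{\alpha\beta}u_\alpha(b'\delta_{\beta7}+b\ell_\beta)\big)\Big]d\sigma .
\end{aligned}\tag{3.10}
$$

Let $\Sigma^2=\sum_\alpha|\nabla_\sigma u_\alpha|^2$. The first two terms in the bracket sum to at most $-\frac74b\Sigma^2+Cas|Yu|^2$. By (3.7) and (3.9), the third term is at most

$$
\frac{6b}{s}\,|\nabla_\sigma u|\,|\nabla_\sigma u_7|+C\chi_1a\,|\nabla_\sigma u|\,\big(\Sigma+|Yu|\big).
$$

Young's inequality and $|\nabla_\sigma u|\le s|Yu|$ bound this by

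$$
\frac32\,b\,|\nabla_\sigma u_7|^2+\frac{6b}{s^2}\,|\nabla_\sigma u|^2+\frac14\,b\,\Sigma^2+Cas\,|Yu|^2 .
$$

With $\Gamma_2$ as in Lemma 7.1, we have $\Sigma^2\ge|\nabla_\sigma u_7|^2+s^{-2}\Gamma_2(u)$. Consequently,

$$
T\le\frac{b}{s^2}\int_{\mathbb S^2}F\Big(6|\nabla_\sigma u|^2-\frac32\Gamma_2(u)\Big)d\sigma+\frac{C}{s^2}\int_{\mathbb S^2}F\,|Yu|^2\,d\sigma .
$$

Since $F$ is even in $\sigma$, Lemma 7.1 shows that the first integral is nonpositive.

We return to the variables $(p,q)$ by (3.5) and (3.6). Lemma 3.1(i) gives $p_0q_0s^2\ge|p-q|^2/4$. Together with (3.4), this yields

$$
\mathcal J'(f)Q^{(1)}(f)\le C\iint\frac{\nabla^Tu\,\mathbf P\,\nabla u}{|p-q|^2}\,F\,dp\,dq\le C\,\mathcal I[f]\,\mathcal J[f]. \tag{3.11}
$$

**Step 3, distant collisions.** Here $Z_j$ acts on $p$, while $q$ and $\varepsilon$ are parameters. Let $\mathscr A$ be the algebra of functions of $p$ that are bounded, together with all their iterated $Z$-derivatives, uniformly in the parameters. Let $\mathscr V=\sum_j\mathscr AZ_j$.

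Functions of $n$ that are smooth on the closed unit ball belong to $\mathscr A$. Examples are $1/p_0$ and $Z_j\log p_0=\hat p_j$. By (3.1), for $X\in\mathscr V$, $Y\in p_0^{-1}\mathscr V$ and $\varphi\in p_0^{-1}\mathscr A$,

$$
\operatorname{div}X\in\mathscr A,\qquad [Y,X]\in p_0^{-1}\mathscr V,\qquad \operatorname{div}Y\in p_0^{-1}\mathscr A,\qquad X\varphi\in p_0^{-1}\mathscr A. \tag{3.12}
$$

Put $\eta_j=Z_j\log\gamma$. Then $\gamma\sum\eta_jZ_j=\gamma p-q$ and $\gamma|\eta|=\varrho$, so $|\eta|\le1$. Formula (3.1) gives

$$
Z_j\eta_k=\delta_{jk}(1-n\cdot\eta)+n_k\eta_j-\eta_j\eta_k ,
$$

and hence $\eta_j\in\mathscr A$. The function $\sqrt{\gamma/(p_0q_0)}$ is bounded and has logarithmic derivatives in $\mathscr A$, so it belongs to $\mathscr A$. The same is true of $\psi=\chi_2\sqrt{\gamma\lambda_\varepsilon}$, because all $(\gamma\partial_\gamma)^l\psi$ are bounded uniformly in $\varepsilon$. It follows that the fields

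$$
X_k=\psi\sqrt{\frac{\gamma}{p_0q_0}}\sum_j(e_k\times\eta)_jZ_j,\qquad X_0=\frac{2\psi^2}{p_0q_0}\sum_j\eta_jZ_j
$$

belong to $\mathscr V$. Lemma 3.1(ii) and (iii), together with $S\nabla_q\gamma=0$, give

$$
Q^{(2)}(f)=\int f(q)\,\operatorname{div}\Big(\sum_{k=1}^3(X_kf)X_k+fX_0\Big)dq. \tag{3.13}
$$

Now let $u=\log f$. The functional $\mathcal J$ is the sum of the three functionals $\mathcal J_W=\int f(Wu)^2$ with $W=Z_j/p_0$. Fix one such $W$ and put $\phi=Wu$. For any vector field $B$ we have $W\operatorname{div}B=\operatorname{div}[W,B]+B(\operatorname{div}W)$. An integration by parts then gives

$$
\mathcal J_W'(f)\operatorname{div}(fB)=2\int f\big(-[W,B]\phi+\phi\,B(\operatorname{div}W)\big)\,dp. \tag{3.14}
$$

For $B=X_0$, another integration by parts turns (3.14) into

$$
2\int f\phi\,\big([W,X_0]u+W\operatorname{div}X_0\big)\,dp\le C(1+\mathcal J[f]).
$$

Next take $B=(Xu)X$ with $X=X_k$, and let $Y=[W,X]\in p_0^{-1}\mathscr V$. Then (3.14) equals

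$$
-2\int f\,(X\phi+Yu)\,X\phi-2\int Xf\,Y\phi+2\int\phi\,Xf\,X(\operatorname{div}W).
$$

In the middle term we use

$$
\int Xf\,Y\phi=\int Yf\,X\phi-\int\phi\,\big([Y,X]f+Xf\operatorname{div}Y-Yf\operatorname{div}X\big).
$$

By (3.12), each term without a derivative of $\phi$ is at most $C\mathcal J[f]$. The remaining terms satisfy

$$
-2\int f\big((X\phi)^2+2\,Yu\,X\phi\big)\le2\int f(Yu)^2\le C\mathcal J[f].
$$

All these bounds are uniform in $q$. So (3.13) gives $\mathcal J'(f)Q^{(2)}(f)\le C(1+\mathcal J[f])$. Adding (3.11) completes the proof. ∎

**Remark 3.5.** Both factors of $P$ have a role. The matrix $I+p\otimes p$ makes small collision surfaces round to leading order, which is why $K$ vanishes at $s=0$. Without this, the term $\Delta_\sigma K$ in (3.10) would produce the nonintegrable singularity $|p-q|^{-3}$. The scalar weight $p_0^{-2}$ ensures that $\mathcal J\le\mathcal I$, so that $\mathcal J$ is integrable in time. Formula (3.10) is the counterpart of [1, Lemma 4.2].

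For $\Lambda>0$ we define the Lyapunov functional

$$
\mathrm E[f]=\log\big(1+\mathcal J[f]\big)+\Lambda H[f].
$$

**Corollary 3.6.** *If $\Lambda$ is large enough, the solutions from Lemma 3.3 satisfy $\frac{d}{dt}\mathrm E[f(t)]\le C$. Moreover, $\mathcal J[f(t)]\le C(1+t^{-1})$.*

*Proof.* Proposition 3.4 and Lemma 3.2 give $\frac d{dt}\log(1+\mathcal J)\le C(1+\mathcal I)\le C(1+D_\varepsilon)$. This proves the first claim.

Let $\tau=\min(t,1)$. By (3.3), there is $t'\in[t-\tau,t]$ with $\mathcal J[f(t')]\le\mathcal I[f(t')]\le C/\tau$. We integrate the first claim from $t'$ to $t$ and use that $H$ is bounded above and below. ∎

## 4 Global regularity

### 4.1 Bounds on the coefficients

We abbreviate $A=A_\varepsilon[f]$, $V=V_\varepsilon[f]$ and $U=\operatorname{div}V$. The regularized equation can be written as

$$
\partial_tf=A:\nabla^2f+(\operatorname{div}A+V)\cdot\nabla f+Uf, \tag{4.1}
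$$

and its solutions satisfy

$$
\frac{d}{dt}\int f\varphi=\int f\big(A:\nabla^2\varphi+(\operatorname{div}A-V)\cdot\nabla\varphi\big). \tag{4.2}
$$

**Lemma 4.1.** *Let $f\in\mathcal C$ be admissible and $0<\varepsilon\le1$.*

*(i) $|A|\le Cp_0^2(1+\mathcal I[f])$ and $|V|+|\operatorname{div}A|\le Cp_0(1+\mathcal I[f])$.*

*(ii) If $f\le M$ with $M\ge1$, then $|A|+|V|+|\operatorname{div}A|+|U|\le CM$, and*

$$
\int_{\varrho\le1}\varrho^{-j}f(q)\,dq\le CM\,p_0^{2j/3-1},\qquad j=1,2. \tag{4.3}
$$

*(iii) $0\le U\le C+U_1$, where $\|U_1\|_{L^{9/5}}\le C(1+\mathcal J[f])^{2/3}$.*

*Proof.* Lemma 3.1(i) and (3.4) give $\int_{\varrho\le1}\varrho^{-2}f\,dq\le Cp_0^2\,\mathcal I[f]$. With Lemma 3.1(iv), this proves (i).

To prove (4.3), split the integral at $\varrho=\delta\le1$. By (3.2) and the energy bound, it is at most $C(Mp_0\delta^{3-j}+\delta^{-j}/p_0)$. We choose $\delta=p_0^{-2/3}$. Lemma 3.1(iv) then gives the bounds on $A$, $V$ and $\operatorname{div}A$ in (ii).

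Since $k_\varepsilon\le C$ for $\varrho\ge1$, we have $U\le C+U_1$ with

$$
U_1(p)=\int_{\varrho\le1}\frac{k_\varepsilon}{p_0}\,\frac{f(q)}{q_0}\,dq .
$$

By (3.2), the kernel $k_\varepsilon p_0^{-1}\mathbf 1_{\varrho\le1}$ has bounded integrals in $p$ and in $q$. Schur's test gives $\|U_1\|_{L^r}\le C\|f/p_0\|_{L^r}$ for $1\le r\le\infty$. This completes (ii).

Finally, Sobolev's inequality for $\sqrt f/p_0$ gives $\|f/p_0^2\|_{L^3}\le C(1+\mathcal J[f])$. Hölder's inequality gives

$$
\|f/p_0\|_{L^{9/5}}\le\|f/p_0^2\|_{L^3}^{2/3}\,\|p_0f\|_{L^1}^{1/3},
$$

and (iii) follows. ∎

### 4.2 Proof of Theorem 2.2

We truncate and mollify $f_0$, add a small multiple of $e^{-p_0}$, and normalize. This produces admissible data $f_0^\varepsilon\in\mathcal C$ that converge to $f_0$ in $L^1(p_0\,dp)$. Let $f^\varepsilon$ be the solutions from Lemma 3.3. We omit the superscript in Steps 1–3.

**Step 1, the $L^\infty$ bound.** Fix $t>0$ and let $\tau=\min(t,1)$. For $k\ge2$, put $v=f^{k/2}$ and $y_k=\int f^k$. Lemma 3.2 gives

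$$
y_k'\le-2\kappa\|\nabla v\|_2^2+k\int Uv^2 .
$$

By the Hölder and Sobolev inequalities,

$$
\int U_1v^2\le C\|U_1\|_{9/5}\,\|v\|_2^{1/3}\,\|\nabla v\|_2^{5/3}.
$$

On $[t-\tau/2,t]$, Corollary 3.6 and Lemma 4.1(iii) give $\|U_1\|_{9/5}^6\le C\tau^{-4}$. We apply Young's inequality and then Nash's inequality $\|v\|_2^{10/3}\le C\|\nabla v\|_2^2\|v\|_1^{4/3}$. The result is

$$
y_k'\le-c\,y_k^{5/3}\,y_{k/2}^{-4/3}+Ck^6\tau^{-4}y_k .
$$

Let $M_k$ be the supremum of $\|f\|_{L^k}$ over $[t-\tau/(2k),t]$. Comparison with the corresponding ordinary differential equation yields

$$
M_k\le(Ck^6\tau^{-4})^{3/(2k)}M_{k/2}.
$$

Since $M_1=1$, iterating over $k=2,4,8,\dots$ gives $\|f(t)\|_\infty\le C\tau^{-6}$.

**Step 2, higher derivatives.** For times bounded away from zero, $A$ is bounded and uniformly elliptic, and $V$ is bounded. The De Giorgi–Nash estimate [10, Chapter III] gives interior $C^\alpha$ bounds on $f$ for some $\alpha\in(0,1)$.

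Let $p$ range over a ball, and write $q=p+h$ with $|h|\le1$. By (7.1) below, $\varrho$ is comparable to $|h|$. At fixed $h$, all $p$-derivatives of $\varrho^2$ and $S$ are $O(|h|^2)$, and those of $\gamma p-q$ and $\gamma q-p$ are $O(|h|)$. Hence the kernels defining $A$, $\operatorname{div}A$, $V$ and $U$, and all their $p$-derivatives at fixed $h$, are bounded by

$$
C\big(|h|^{-2}+\varepsilon^2(\varepsilon+|h|)^{-5}\big).
$$

This function is integrable over $|h|\le1$, uniformly in $\varepsilon$. Away from the diagonal we use Lemma 3.1(v). It follows that the $C^{k,\alpha}(B_R)$ norms of the coefficients of (4.1) are at most $C_{k,R}(1+\|f\|_{C^{k,\alpha}(B_{R+1})})$.

For uniformly parabolic equations with coefficients in $L^\infty_tC^{k,\alpha}_p$, the interior Schauder estimate [3] bounds the solution in $L^\infty_tC^{k+2,\alpha}_p$. We apply it repeatedly. Together with (4.1), this bounds all $p$-derivatives of $f$ and $\partial_tf$ on $[\tau,\infty)\times B_R$, uniformly in $\varepsilon$.

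**Step 3, tails and initial time.** For $R\ge1$, the function $\varphi_R=p_0^2/(R+p_0)$ satisfies $p_0|\nabla\varphi_R|+p_0^2|\nabla^2\varphi_R|\le C\varphi_R$. By (4.2), Lemma 4.1(i) and (3.3),

$$
\int f(t)\,\varphi_R\le e^{C(1+t)}\int f_0^\varepsilon\,\varphi_R. \tag{4.4}
$$

Since $\varphi_R\ge p_0/2$ for $p_0\ge R$, the energy is tight on bounded time intervals, uniformly as $\varepsilon\to0$.

For $\varphi\in C_c^\infty$, Lemma 3.1(i) and (iv) give $|\Phi_\varepsilon|\,|\nabla\varphi(p)-\nabla\varphi(q)|^2\le C_\varphi$. The weak form (7.2) and the Cauchy–Schwarz inequality then give $|\frac{d}{dt}\int f\varphi|\le C_\varphi D_\varepsilon^{1/2}$. By (3.3),

$$
\Big|\int(f(t)-f_0^\varepsilon)\,\varphi\Big|\le C_\varphi\sqrt t. \tag{4.5}
$$

**Step 4, the limit $\varepsilon\to0$.** Along a subsequence, $f^\varepsilon$ converges to some $f$ in every $C^k_{\rm loc}$ and in $L^1(p_0\,dp)$, locally uniformly in $t>0$. By dominated convergence and the bounds of Step 2, $A_\varepsilon[f^\varepsilon]\to A[f]$ and $V_\varepsilon[f^\varepsilon]\to V[f]$ in the same $C^k_{\rm loc}$ sense.

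Thus $f$ solves (2.1) with the stated regularity, and it conserves mass, momentum and energy. The initial datum is attained by (4.5). The bounds (2.2) follow from Step 1, Corollary 3.6 and the lower semicontinuity of $\mathcal J$. ∎

### 4.3 Proof of Theorem 2.3

The approximating data can be chosen with $f_0^\varepsilon\le Cp_0^{-l}$. The maximum principle for (4.1) and Lemma 4.1(ii) give

$$
\frac{d}{dt}\|f^\varepsilon\|_\infty\le C(1+\|f^\varepsilon\|_\infty)\|f^\varepsilon\|_\infty .
$$

This bounds $f^\varepsilon$ on a time interval independent of $\varepsilon$. Step 1 above bounds it at all later times.

All coefficients of (4.1) are therefore bounded, and $Ce^{Ct}p_0^{-l}$ is a supersolution for large $C$. Testing the equation with $p_0^4f^\varepsilon$ and using $A\ge\kappa I$ bounds $p_0^2\nabla f^\varepsilon$ in $L^2((0,T)\times\mathbb R^3)$. These estimates pass to the limit, so $f$ satisfies (2.3). Likewise, $A[f]$ and $V[f]$ are bounded, and $A[f]\ge\kappa I$.

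Let $\tilde f$ be another solution in the class (2.3). Then $g=f-\tilde f$ solves

$$
\partial_tg=\operatorname{div}\big(A[f]\nabla g+V[f]g+A[g]\nabla\tilde f+V[g]\tilde f\big),\qquad g(0)=0 .
$$

We estimate the last two terms with Lemma 3.1(iv) and (3.2). The Cauchy–Schwarz inequality gives $\|A[g]\|_\infty\le C\|p_0^2g\|_2$. Schur's test gives $\|V[g]\|_{L^\infty+L^2}\le C\|p_0^2g\|_2$. Also, $p_0^2\tilde f$ is bounded in $L^2\cap L^\infty$.

It follows that $p_0^2g\in L^2_tH^1$ has time derivative in $L^2_tH^{-1}$, so we may test the equation with $p_0^4g$. Using ellipticity, we obtain

$$
\frac{d}{dt}\|p_0^2g\|_2^2\le C\big(1+\|p_0^2\nabla\tilde f\|_2^2\big)\,\|p_0^2g\|_2^2 .
$$

Grönwall's lemma gives $g=0$. ∎

## 5 Trend to equilibrium

*Proof of Theorem 2.4.* **Step 1, no energy escapes to infinity.** We work with $f^\varepsilon$ for $t\ge1$, where it is uniformly bounded. By Lemma 3.1(iii),

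$$
(\operatorname{div}A-V)\cdot\hat p=-2\int\frac{\lambda_\varepsilon(\gamma+1)}{p_0q_0}\,(p-q)\cdot\hat p\;f^\varepsilon(q)\,dq .
$$

The integrand is nonnegative for $|q|\le|p|$, and $\lambda_\varepsilon(\gamma+1)\ge1$. So for large $p$, the ball $\{q_0\le2E_0+2\}$ contributes at most a fixed negative constant. The region $|q|>|p|$ contributes $O(p_0^{-1})$ where $\varrho\ge1$. Where $\varrho\le1$, it contributes $O(p_0^{-2/3})$ by (4.3).

Hence there are $c_1,C_1,R_1>0$ with the following property. For every increasing convex function $\phi$ of $p_0$,

$$
A:\nabla^2\phi+(\operatorname{div}A-V)\cdot\nabla\phi\le C_1\phi''-2c_1\phi'+C\phi'\,\mathbf 1_{p_0\le R_1}.
$$

Let $\delta=c_1/C_1$ and $\phi_R=\log(1+e^{\delta(p_0-R)})$, so that $\phi_R''\le\delta\phi_R'$. Given $T\ge1$, put $R(t)=R+c_1(T-t)$. Then (4.2) yields

$$
\frac{d}{dt}\int f^\varepsilon\phi_{R(t)}\le Ce^{-\delta R(t)},\qquad 1\le t\le T .
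$$

We integrate over $[1,T]$ and let $\varepsilon\to0$. This gives

$$
\delta\int(p_0-R)_+\,f(T)\,dp\le\int f(1)\,\phi_R\,dp+Ce^{-\delta R}.
$$

The right side does not depend on $T$ and tends to zero as $R\to\infty$. Therefore $\{f(t)\}_{t\ge1}$ is relatively compact in $L^1(p_0\,dp)$ and in every $C^k_{\rm loc}$.

**Step 2, identification of the limit.** Define

$$
d_R(t)=\iint_{B_R\times B_R}\big|(\hat p-\hat q)\times\big(f(q)\nabla f(p)-f(p)\nabla f(q)\big)\big|^2\,dp\,dq .
$$

Lemma 3.1(ii), (3.3) and the $L^\infty$ bound give $\int_1^\infty d_R\,dt<\infty$. By Step 2 of Section 4.2, $d_R$ is Lipschitz continuous on $[1,\infty)$. Hence $d_R(t)\to0$ as $t\to\infty$.

Let $g$ be a limit point of $f(t)$. On the open set $\{g>0\}$, the vector $\nabla\log g(p)-\nabla\log g(q)$ is a multiple of $\hat p-\hat q$. Summing around a nondegenerate triangle of velocities shows that the three factors agree. The factor is therefore constant, and $\nabla\log g=b-\beta\hat p$ on $\{g>0\}$.

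Since this gradient is bounded, $g$ cannot vanish at a boundary point of that set. So $g$ is positive everywhere and has the form (1.2). By Step 1, it has the mass, momentum and energy of $f_0$.

Two distributions $g_1,g_2$ of the form (1.2) with the same mass, momentum and energy satisfy $\int(g_1-g_2)\log(g_1/g_2)=0$, so they coincide. The limit point is thus unique, which proves the theorem. ∎

## 6 Conclusion and Outlook

We have obtained the following for the homogeneous relativistic Landau equation with Coulomb interaction:

(a) global classical solutions for all data of finite mass, energy and entropy, with an $L^\infty$ bound that depends only on these quantities and is uniform for times away from zero;

(b) uniqueness for bounded data with polynomial decay, which rules out blow-up of regular solutions;

(c) convergence to the Maxwell–Jüttner distribution.

We do not claim that $\mathcal J$ is monotone. It was enough to choose the metric so that the relativistic corrections are one order less singular than the leading terms.

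We do not expect the power $t^{-6}$ in (2.2) to be optimal. Uniqueness under Assumption 2.1 alone and a rate of convergence in Theorem 2.4 are not addressed here. It would also be natural to try the same metric on the relativistic Boltzmann equation without angular cutoff.

## 7 Appendix

### 7.1 Proof of Lemma 3.1

(i) We have $\gamma\ge p_0(q_0-|q|)\ge p_0/(2q_0)$, and $\gamma\le2p_0q_0$ is clear. The last inequality follows from

$$
\gamma-1=\frac{|p-q|^2+|p\times q|^2}{p_0q_0+1+p\cdot q}, \tag{7.1}
$$

since the denominator is at most $2p_0q_0$.

(ii) The first formula for $S$ follows by expansion. The four-vector $\gamma\mathbf p-\mathbf q$ lies in $\mathbf p^\perp$ and has length $\varrho$. We normalize it and complete it to an orthonormal basis of $\mathbf p^\perp$. Then (3.1) gives the second formula.

The time component of each of the two added basis vectors equals both $w_i\cdot\hat p$ and $w_i\cdot\hat q$. Hence $w_i\perp\hat p-\hat q$. The Euclidean Gram matrix of $w_1,w_2$ is at least the identity, so $S\ge\varrho^2I$ on $(\hat p-\hat q)^\perp$. It remains to note that

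$$
\lambda_\varepsilon\varrho^2\ge\frac{\varrho^2}{\gamma}\ge\gamma-1=\frac{p_0q_0}{2}\Big(|\hat p-\hat q|^2+(p_0^{-1}-q_0^{-1})^2\Big).
$$

(iii) We have $\nabla_q\gamma=p_0(\hat q-\hat p)$, and so $S\nabla_q\gamma=0$. Direct computation gives

$$
\operatorname{div}_qS=3(\gamma p-q)+\frac{p_0}{q_0}(\gamma q-p),\qquad \frac{Sq}{q_0^2}=(\gamma p-q)+\frac{p_0}{q_0}(\gamma q-p).
$$

Hence $\operatorname{div}_q(S/q_0)=2(\gamma p-q)/q_0$. This proves the first formula, and the second follows by symmetry. Next,

$$
(\gamma p-q)\cdot\nabla_p\gamma=\varrho^2,\qquad \operatorname{div}_p\frac{\gamma p-q}{p_0}=\frac{3\gamma}{p_0}.
$$

Thus $k_\varepsilon=2(3\gamma\lambda_\varepsilon+\varrho^2\partial_\gamma\lambda_\varepsilon)$, which is the stated expression.

(iv) For $\varrho\le1$ we use $|S|\le\varrho^2p_0^2$. For $\varrho\ge1$ we use $|S|\le C\gamma p_0q_0$, which follows from (i). The bounds on the divergences follow from $|\gamma p-q|\le\varrho p_0$ and symmetry.

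(v) Every derivative of $\gamma$ is $O(\gamma)$. Indeed, $|\nabla_p\gamma|\le\varrho$, higher $p$-derivatives are $O(q_0/p_0)$, and mixed derivatives are bounded. The $q$-derivatives are treated by symmetry.

By (i), $S/(p_0q_0)$ and all its derivatives are then $O(\gamma)$. The function $\lambda_\varepsilon$ and all its derivatives are $O(\gamma^{-1})$, with constants depending only on a lower bound for $\varepsilon^2+\varrho^2$. ∎

### 7.2 An inequality on the sphere

For a smooth function $u$ on $\mathbb S^2$, let

$$
\Gamma_2(u)=\sum_j|\nabla_\sigma\Omega_ju|^2,\qquad \Omega_j=(e_j\times\sigma)\cdot\nabla_\sigma .
$$

The next inequality is due to Guillen and Silvestre [7], who obtain the better constant $19/4$. We include a short proof of the version we need.

**Lemma 7.1.** *If $F=e^u$ is smooth and even on $\mathbb S^2$, then*

$$
\int F\,\Gamma_2(u)\,d\sigma\ge\frac{13}{3}\int F\,|\nabla_\sigma u|^2\,d\sigma .
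$$

*Proof.* Put $x=\Delta_\sigma u$ and $y=|\nabla_\sigma u|^2$. Since the $\Omega_j$ commute with $\Delta_\sigma$, we have $\Gamma_2=\frac12\Delta_\sigma y-\nabla_\sigma u\cdot\nabla_\sigma x$. Bochner's formula gives $\Gamma_2\ge\frac12x^2+y$. Integration by parts gives

$$
\int F\,\Gamma_2=\int F\,(x+y)\big(x+\tfrac y2\big).
$$

The first nonzero eigenvalue of $-\Delta_\sigma$ on even functions is $6$. Applied to $\sqrt F$, this yields $6\int Fy\le\int F(x+\frac y2)^2$. Finally,

$$
\big(x+\tfrac y2\big)^2=(x+y)\big(x+\tfrac y2\big)+\tfrac14x^2-\tfrac14(x+y)^2 .
$$

Hence $6\int Fy\le\int F\Gamma_2+\frac12\int F(\Gamma_2-y)$, which is the claim. ∎

### 7.3 Proof of Lemma 3.3

In this proof, constants may depend on $\varepsilon$. Denote the initial datum by $f_{\rm in}$. Consider probability densities $g\in C([0,\tau];L^1)$ with $\|g(t)-f_{\rm in}\|_1\le\delta$.

By Lemma 3.1(v), $A_\varepsilon[g]$ and $V_\varepsilon[g]$ are continuous in time with values in $C_b^\infty$, with bounds independent of $g$. By Lemma 3.2, $A_\varepsilon[g]\ge\frac\kappa2I$ if $\delta$ is small. We solve the linear equation

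$$
\partial_tf=\operatorname{div}\big(A_\varepsilon[g]\nabla f+V_\varepsilon[g]f\big),\qquad f(0)=f_{\rm in}.
$$

Since $\nabla p_0\in C_b^\infty$, the function $h=fe^{p_0}$ solves a uniformly parabolic equation whose coefficients have the same regularity. Linear Schauder theory [12] gives a solution with $\|h(t)\|_{C_b^{k,\alpha}}\le C_ke^{C_kt}\|h(0)\|_{C_b^{k,\alpha}}$ for all $k\ge2$. The maximum principle gives $\inf h(t)\ge e^{-Ct}\inf h(0)$.

The linear evolution preserves mass and does not increase the $L^1$ norm. The difference of two solutions has a source term bounded in $L^1$ by $C\|g_1-g_2\|_1\|h\|_{C_b^2}$. Hence, for small $\tau$, the map $g\mapsto f$ is a contraction of the above set into itself.

Its fixed point satisfies

$$
\frac{d}{dt}\int f\varphi=-\frac12\iint\big(\nabla\varphi(p)-\nabla\varphi(q)\big)^T\Phi_\varepsilon\big(\nabla\log f(p)-\nabla\log f(q)\big)f(p)f(q)\,dp\,dq. \tag{7.2}
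$$

Since $S(\hat p-\hat q)=0$, this gives the conservation laws. The same computation with $\varphi=\log f$ gives the entropy identity.

The solution therefore stays admissible. The linear estimates keep $h$ bounded in every $C_b^k$ on bounded time intervals, so the construction can be continued for all times. ∎
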